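# Space-filling SLE is determined by its topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Holden and Sun proved that whole-plane space-filling SLE$_\kappa$, $\kappa>4$, is determined by its two Euclidean contour functions, which record boundary lengths as functions of area. We show that neither lengths nor areas are needed. The set of pairs of times at which the curve visits the same point, known only up to a homeomorphism of the time axis, determines $\kappa$ and determines the curve up to a similarity. More generally, outside a single null set of curves, every homeomorphism between planar domains that carries one space-filling SLE to another is conformal or anticonformal. For $\kappa\ge 8$, one of the two trees, viewed as a subset of the plane up to homeomorphisms of the plane, already determines the curve up to similarity and time reversal. This applies to the scaling limit of the uniform spanning tree.

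## 1. Introduction

Let $\kappa>4$. Let $\eta:\mathbb R\to\mathbb C$ be whole-plane space-filling SLE$_\kappa$ from $\infty$ to $\infty$, parametrized by area, with $\eta(0)=0$. Its law $P_\kappa$ is a measure on $\mathcal C=C(\mathbb R,\mathbb C)$, which carries the topology of locally uniform convergence. The contour functions $Z=(L,R)$ record the changes in the $(1+2/\kappa)$-dimensional Minkowski contents of the left and right frontiers of $\eta((-\infty,t])$, with $Z_0=0$. A *similarity* is a map $z\mapsto az+b$ or $z\mapsto a\bar z+b$ with $a\ne0$.

### 1.1 Previous results

Holden and Sun [HS, Theorem 1.4] proved that $Z$ determines $\eta$ up to rotation. For $\kappa=8$ they also proved that $Z$ modulo time change determines $Z$. They left this open for other $\kappa$ [HS, Theorem 1.3(iii)].

The analogue of the first result for quantum lengths and areas is due to Duplantier, Miller and Sheffield [DMS, Theorem 1.11]. Gwynne, Miller and Sheffield [GMS] made it constructive by embedding the adjacency graph of curve segments of equal quantum area. All these results take a natural measure of area or length as part of the data.

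Related rigidity theorems assume analytic or metric control on the map. McEnteggart, Miller and Qian [MMQ] treat homeomorphisms that are conformal off an SLE curve. Miller and Tian [MT] treat quasisymmetric maps of the Brownian sphere.

For the topology alone, the strongest result I know is Yearwood's [Y]: for $\kappa>4$, two *independent* chordal SLE$_\kappa$ curves are almost surely not related by a homeomorphism. He conjectured the same for two curves with different parameters. The topological structure of the curves with $\kappa\ge8$ and of their trees is studied in [CL, CG].

### 1.2 New results

We show that the topological type of a space-filling SLE is a complete invariant.

Let $\eta,\tilde\eta$ be curves and let $U,V\subset\mathbb C$ be domains (nonempty, open and connected). A homeomorphism $\varphi:U\to V$ is a *conjugacy from $\eta$ to $\tilde\eta$* if there is a homeomorphism $s:\eta^{-1}(U)\to\tilde\eta^{-1}(V)$ such that
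$$\varphi\circ\eta=\tilde\eta\circ s\qquad\text{on }\eta^{-1}(U).$$
No further regularity of $\varphi$ or $s$ is assumed. The map $s$ may permute or reverse the components of $\eta^{-1}(U)$.

**Theorem 1.** *For each $\kappa>4$ there is a Borel set $\Omega_\kappa\subset\mathcal C$ with $P_\kappa(\Omega_\kappa)=1$ such that the following holds. If $\eta\in\Omega_\kappa$, $\tilde\eta\in\Omega_{\tilde\kappa}$, and $\varphi:U\to V$ is a conjugacy from $\eta$ to $\tilde\eta$, then $\kappa=\tilde\kappa$ and $\varphi$ is conformal or anticonformal.*

The exceptional set depends neither on $\varphi$ nor on the other curve. The theorem therefore applies to every coupling of two SLEs.

For $\gamma\in\mathcal C$, let $\mathcal E(\gamma)=\{(u,v)\in\mathbb R^2:\gamma(u)=\gamma(v)\}$.

**Corollary 2 (self-intersections).** *Let $\eta\in\Omega_\kappa$ and $\tilde\eta\in\Omega_{\tilde\kappa}$. If $\mathcal E(\tilde\eta\circ s)=\mathcal E(\eta)$ for a homeomorphism $s$ of $\mathbb R$, then $\kappa=\tilde\kappa$, the map $s$ is affine, and $\tilde\eta\circ s=S\circ\eta$ for a similarity $S$.*

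*Moreover, there is a Borel map $\Psi_\kappa$ from closed subsets of $\mathbb R^2$ to $\mathcal C$ such that $\Psi_\kappa(\mathcal E(\eta\circ s))$ is the image of $\eta\circ s$ under a similarity, for every $\eta\in\Omega_\kappa$ and every homeomorphism $s$ of $\mathbb R$.*

Write $u\sim_L v$ if $L_u=L_v=\min_{[u\wedge v,u\vee v]}L$, and define $\sim_R$ in the same way. These relations describe how the two trees are glued, without specifying any lengths.

**Corollary 3 (contour functions).** *Let $\kappa>4$, and let $(\eta,Z)$ and $(\tilde\eta,\tilde Z)$ be two copies of the curve with its contour functions, coupled in any way. Almost surely, the following holds for every increasing homeomorphism $s$ of $\mathbb R$.*

*(a) If $s$ carries $\sim_L$ and $\sim_R$ to $\sim_{\tilde L}$ and $\sim_{\tilde R}$, then $\tilde\eta\circ s$ is the image of $\eta$ under a similarity.*

*(b) If $\tilde Z\circ s=Z$, then $s$ is a translation and this similarity is an orientation-preserving isometry. If also $s(0)=0$, then $\tilde Z=Z$ and $\tilde\eta$ is a rotation of $\eta$.*

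Theorem 1.4 of [HS] is the case $s=\mathrm{id}$ of (b), applied to two copies that are conditionally independent given $Z$. Part (b) also extends [HS, Theorem 1.3(iii)] to every $\kappa>4$, with time $0$ marked. Without the mark, it recovers $Z$ up to a time shift.

The *skeleton* of the left tree is
$$\mathcal T_L=\{\eta(u):u\sim_Lv\text{ for some }v\ne u\}\subset\mathbb C,$$
and $\mathcal T_R$ is defined likewise. For $\kappa=8$, the set $\mathcal T_L$ is the trunk of the scaling limit of the uniform spanning tree.

**Corollary 4 (one tree).** *Let $\kappa,\tilde\kappa\ge8$, and couple $\eta\sim P_\kappa$ and $\tilde\eta\sim P_{\tilde\kappa}$ in any way. Almost surely, if a homeomorphism $\varphi$ of $\mathbb C$ maps $\mathcal T_L$ onto $\tilde{\mathcal T}_L$, then $\kappa=\tilde\kappa$, and $\varphi$ is a similarity and a conjugacy from $\eta$ to $\tilde\eta$.*

**Corollary 5 (chordal SLE).** *Let $\kappa,\tilde\kappa\ge8$. Let $\gamma,\tilde\gamma$ be chordal SLE$_\kappa$ and SLE$_{\tilde\kappa}$ in $(\mathbb H,0,\infty)$, coupled in any way. Almost surely, if a homeomorphism $\varphi$ of $\overline{\mathbb H}$ maps $\gamma$ to $\tilde\gamma$ up to increasing reparametrization, then $\kappa=\tilde\kappa$, and $\varphi(z)=az$ or $\varphi(z)=-a\bar z$ for some $a>0$.*

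In particular, Yearwood's conjecture holds when both parameters are at least $8$. We make no claim about non-space-filling SLE.

### 1.3 Method

As in [DMS, HS], we compare two samples through the homeomorphism relating them. In [HS] this map preserves area, and its law is stationary and scale invariant. None of that is available here. Instead we follow the outline of Mostow's rigidity theorem [M]: we prove that $\varphi$ is quasiconformal, and then use ergodicity to identify its derivative.

The main step is quasiconformality. It would follow from a length–area argument if both curves were $1/2$-Hölder, but SLE has no such parametrization [HY]. We show that at *every* time the Hölder bound holds at two thirds of the dyadic scales. Two sets of scales of density $2/3$ intersect, even after one of them is shifted by $m$. So, whatever the time change is, we can find good scales for the two curves in any prescribed ratio $2^m$. Each ratio gives a length–area inequality, and optimizing over $m$ gives quasiconformality.

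That control at some scales can suffice for quasiconformality is in the spirit of [HK]. Finding many good scales by a union bound is a standard device; see for example [MQ].

## 2. Preliminaries

We write $|A|$ for Lebesgue measure on $\mathbb R$ or $\mathbb C$. A *filling curve* is a surjective $\eta\in\mathcal C$ such that $|\eta(t)|\to\infty$ as $|t|\to\infty$ and $|\eta([u,v])|=v-u$ for all $u<v$. Such a map is proper, hence closed.

**Lemma 6.** *A filling curve $\eta$ maps null sets to null sets, and $|\eta^{-1}(A)|=|A|$ for Borel $A\subset\mathbb C$. Almost every time $t$ is simple, meaning that $\eta^{-1}(\eta(t))=\{t\}$.*

*Proof.* Covering by intervals shows that $\eta$ does not increase outer measure. Let $I$ be a compact interval and let $A\subset\eta(I)$ be Borel. Then $|A|\le|\eta^{-1}(A)\cap I|$, and the same holds for $\eta(I)\setminus A$. The sum of these two inequalities is the equality $|\eta(I)|=|I|$, so both are equalities. Now let $I\uparrow\mathbb R$.

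Every multiple point lies in $\eta([q-N,q])\cap\eta([q,q+N])$ for some $q\in\mathbb Q$ and $N\in\mathbb N$. This set has area $N+N-2N=0$. ∎

For $t\in\mathbb R$ and $r>0$ put
$$\eta_{t,r}(u)=\frac{\eta(t+r^2u)-\eta(t)}{r}.$$
The proof of Theorem 1 uses four known facts about $\eta\sim P_\kappa$.

**(F1)** Almost surely $\eta$ is a filling curve. For fixed $t,r,\theta$, each of $\eta_{t,r}$, $e^{i\theta}\eta$ and $\eta(-\,\cdot)$ has law $P_\kappa$. See [MS], [DMS, §1.4.1] and, for stationarity of increments, [HS, Lemma 2.3].

**(F2)** The curve is a measurable function of a whole-plane Gaussian free field $h$ modulo $2\pi\chi$, where $\chi=\sqrt\kappa/2-2/\sqrt\kappa$. The construction commutes with dilations, which preserve the law of $h$ [MS]. The germ $\sigma$-algebra $\bigcap_{\rho>0}\sigma(h|_{B_\rho(0)})$ is trivial [HS, Lemma 2.2].

**(F3)** Let $\tau_r=\inf\{t\ge0:|\eta(t)|=r\}$. There are $\delta,p\in(0,1)$, depending only on $\kappa$, with the following property. For each $\varepsilon\in(0,1)$, conditionally on $\eta|_{[0,\tau_1]}$, the set $\eta([\tau_1,\tau_{1+\varepsilon}])$ contains a ball of radius $\delta\varepsilon$ with probability at least $p$ [GHM, Lemma 3.1].

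**(F4)** The boundary of $\eta((-\infty,0])$ is the union of two whole-plane SLE$_{16/\kappa}(2-16/\kappa)$ curves [MS]. Its Hausdorff dimension is almost surely $1+2/\kappa$, by [B] and local absolute continuity.

## 3. The set $\Omega_\kappa$

Let $c>0$. An integer $k$ is *$c$-good for $(\eta,t)$* if
$$|\eta(t+u)-\eta(t)|\le2^{-k}\qquad\text{whenever }|u|\le c\,4^{-k}.$$
The curve $\eta$ is *$c$-regular* if for each $N$ there is $n_0$ such that, for all $n\ge n_0$ and all $t\in[-N,N]$, at least $2n/3$ of the integers $k\in(n,2n]$ are $c$-good for $(\eta,t)$. Both properties persist when $c$ is decreased.

A time $t$ is *$\kappa$-typical for $\eta$* if
$$\frac1X\int_0^X\delta_{\eta_{t,e^{-x}}}\,dx\longrightarrow P_\kappa\qquad\text{weakly as }X\to\infty.$$

**Proposition 7.** *There is $c=c(\kappa)>0$ such that $\eta\sim P_\kappa$ is almost surely $c$-regular. Moreover, $0<\mathbb E|\eta(1)|^2<\infty$.*

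*Proof.* Let $\mathcal F_r=\sigma(\eta|_{[0,\tau_r]})$. For an integer $j\ge2$, put $\varepsilon=2^{1/j}-1$, so that $1/(2j)\le\varepsilon<1$. Apply (F3), rescaled, successively at the radii $2^{i/j}r/2$ for $i=0,\dots,j-1$. If any of these $j$ trials succeeds, then $\eta([0,\tau_r])$ contains a ball of radius $\delta r/(4j)$. With $a=\pi\delta^2/16$, this gives
$$\mathbb P\big[\tau_r<a j^{-2}r^2\,\big|\,\mathcal F_{r/2}\big]\le(1-p)^j. \tag{1}$$

Taking $r=j/\sqrt a$ yields $\mathbb P[|\eta(1)|>j/\sqrt a]\le(1-p)^j$, so the second moment is finite. It is positive, since otherwise scaling would make $\eta$ constant on $[0,\infty)$.

Now fix $j$ with $(1-p)^j\le2^{-36}$, and put $c=a/(8j^2)$. The event
$$H_k=\{\tau_{2^{-k-1}}<2c\,4^{-k}\}$$
is the event in (1) with $r=2^{-k-1}$, and it belongs to $\mathcal F_{2^{-k-1}}$. By successive conditioning, any $\ell$ distinct events $H_k$ occur together with probability at most $2^{-36\ell}$. Summing over subsets, the probability that $H_k$ occurs for at least $n/6$ values of $k\in(n,2n]$ is at most $2^n2^{-6n}=2^{-5n}$.

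By (F1), this bound applies both forwards and backwards from any fixed time $v$. So, except with probability $2\cdot2^{-5n}$, at least $2n/3$ values of $k\in(n,2n]$ satisfy
$$|\eta(v+u)-\eta(v)|\le2^{-k-1}\qquad\text{whenever }|u|\le2c\,4^{-k}. \tag{2}$$
The grid $c\,16^{-n}\mathbb Z\cap[-n,n]$ has $O(n2^{4n})$ points. By the Borel–Cantelli lemma, almost surely the preceding statement holds at every grid point for all large $n$.

Given $t\in[-n,n]$, choose a grid point $v$ with $|t-v|\le c\,16^{-n}$. Suppose that $k\le2n$ satisfies (2) and $|u|\le c\,4^{-k}$. Then $t$ and $t+u$ are both within $2c\,4^{-k}$ of $v$, so $|\eta(t+u)-\eta(t)|\le2^{-k}$. Thus $k$ is $c$-good for $(\eta,t)$. ∎

**Proposition 8.** *For $\eta\sim P_\kappa$, almost surely, almost every time is $\kappa$-typical.*

*Proof.* The flow $\gamma\mapsto\gamma_{0,e^{-x}}$ preserves $P_\kappa$. We check that it is ergodic.

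Let $A$ be an invariant Borel set and let $\varepsilon>0$. For some $\rho$, the event $\{\eta\in A\}$ differs by probability at most $\varepsilon$ from an event in $\sigma(h|_{B_\rho(0)})$. By dilating $h$ and using the invariance of $A$, the same is true for every $\rho>0$. Since $\varepsilon$ is arbitrary, $\mathbb P[\eta\in A\mid h|_{B_\rho(0)}]=\mathbf 1_{\{\eta\in A\}}$ for every $\rho$. Backward martingale convergence and (F2) give $P_\kappa(A)\in\{0,1\}$.

Apply Birkhoff's theorem to a countable convergence-determining family of bounded continuous functions on $\mathcal C$. It shows that time $0$ is almost surely typical. By (F1), so is every fixed time. Fubini's theorem completes the proof. ∎

Let $\Omega_\kappa$ be a Borel set of full $P_\kappa$-measure consisting of $c(\kappa)$-regular filling curves for which almost every time is $\kappa$-typical.

## 4. Conjugacies are quasiconformal

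This section is deterministic. We use the following standard results [AIM, Chapters 2 and 3].

- A planar homeomorphism in $W^{1,1}_{\rm loc}$ is differentiable almost everywhere (Gehring–Lehto). On a domain, its Jacobian does not change sign.
- An orientation-preserving homeomorphism $\varphi\in W^{1,2}_{\rm loc}$ with $\|D\varphi\|^2\le K\det D\varphi$ almost everywhere is, by definition, quasiconformal. Such a map and its inverse preserve null sets, and $\det D\varphi>0$ almost everywhere.
- If in addition $\bar\partial\varphi=0$ almost everywhere, then $\varphi$ is conformal (Weyl's lemma).

**Proposition 9.** *Let $\eta,\tilde\eta$ be $c$-regular filling curves, and let $\varphi:U\to V$ be a conjugacy from $\eta$ to $\tilde\eta$. Then $\varphi$ or $\bar\varphi$ is quasiconformal.*

*Proof.* Let $O=\eta^{-1}(U)$ and let $s$ be the time change. It is continuous and strictly monotone on each component of $O$. Define a locally finite Borel measure on $U$ by $\mu(A)=|\varphi(A)|$.

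Fix $m\in\mathbb Z$, put $\Lambda=2^m$, and define a measure on $O$ by
$$\nu(E)=|E|+\Lambda^{-2}|s(E)|.$$
For $A\subset U$ we have $s(\eta^{-1}(A))=\tilde\eta^{-1}(\varphi(A))$. Writing $dz$ for area measure, Lemma 6 therefore gives
$$\eta_*\nu=dz+\Lambda^{-2}\mu\qquad\text{on }U. \tag{3}$$

We claim that for every unit vector $e$ and every complex-valued $g\in C_c^\infty(U)$,
$$\Big|\int\varphi\,\partial_eg\,dz\Big|\le\frac6c\Big(\Lambda\int|g|\,dz+\Lambda^{-1}\int|g|\,d\mu\Big). \tag{4}$$
To prove this, choose a compact neighbourhood $Q\subset U$ of $\operatorname{supp}g$. Since $\eta$ is proper, $\eta^{-1}(Q)$ is covered by finitely many disjoint compact intervals $I_1,\dots,I_\ell\subset O$.

*Step 1: a partition adapted to both curves.* Take $n>3|m|$ so large that the regularity condition holds for $\eta$ on $\bigcup_j I_j$ and for $\tilde\eta$ on $\bigcup_j s(I_j)$.

Let $t\in\bigcup_j I_j$. At least $2n/3$ integers $k\in(n,2n]$ are $c$-good for $(\eta,t)$. For at least $2n/3-|m|>n/3$ integers $k\in(n,2n]$, the integer $k-m$ is $c$-good for $(\tilde\eta,s(t))$. Some $k$ therefore has both properties. Choose one and put $r(t)=2^{-k}\in[4^{-n},2^{-n}]$.

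Suppose that $P=[t,t']\subset I_j$ and $\nu(P)\le c\,r(t)^2$. Then $|P|\le c\,r(t)^2$ and $|s(P)|\le c\,(\Lambda r(t))^2$. By the choice of $k$,
$$\eta(P)\subset\overline B_{r(t)}(\eta(t)),\qquad \varphi(\eta(P))=\tilde\eta(s(P))\subset\overline B_{\Lambda r(t)}(\varphi(\eta(t))). \tag{5}$$

Partition each $I_j$ from left to right as follows. From the current point $t$, advance to the point $t'$ with $\nu([t,t'])=c\,r(t)^2$, or to the right endpoint of $I_j$ if that comes first. Every full step has $\nu$-mass at least $c\,16^{-n}$, so the procedure ends.

We obtain finitely many intervals $P_i=[t_i,t_i']$ with disjoint interiors, and radii $r_i=r(t_i)$. All of them satisfy (5). All but at most $\ell$ of them satisfy $r_i^2=\nu(P_i)/c$.

*Step 2: length and area.* Let $0<\varepsilon<\frac12\operatorname{dist}(\operatorname{supp}g,\mathbb C\setminus Q)$, and take $n$ so large that also $2^{-n}\le\varepsilon/4$. Let $W_i$ be the set of $z$ for which the segment $[z,z+\varepsilon e]$ meets $\overline B_{r_i}(\eta(t_i))$. Then
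$$|W_i|=2r_i\varepsilon+\pi r_i^2\le3r_i\varepsilon.$$

For $z\in\operatorname{supp}g$, the segment $[z,z+\varepsilon e]$ is covered by the sets $\eta(P_i)$ with $z\in W_i$. By (5), its image under $\varphi$ is a connected set covered by the corresponding discs of radii $\Lambda r_i$. Hence
$$|\varphi(z+\varepsilon e)-\varphi(z)|\le\sum_i2\Lambda r_i\mathbf 1_{W_i}(z).$$

Put $g_\varepsilon(w)=\max_{|z-w|\le2\varepsilon}|g(z)|$. Every point of $W_i$ is within $2\varepsilon$ of every point of $\eta(P_i)$, so $\sup_{W_i}|g|\le\min_{P_i}g_\varepsilon\circ\eta$. Therefore
$$
\begin{aligned}
\int|g(z)|\,\frac{|\varphi(z+\varepsilon e)-\varphi(z)|}{\varepsilon}\,dz
&\le6\Lambda\sum_ir_i^2\min_{P_i}g_\varepsilon\circ\eta\\
&\le\frac{6\Lambda}{c}\int_Og_\varepsilon\circ\eta\,d\nu+6\Lambda\,\ell\,4^{-n}\|g\|_\infty.
\end{aligned}
$$
Let $n\to\infty$ and apply (3). Then let $\varepsilon\to0$. The functions $g_\varepsilon$ are supported in $Q$ and converge uniformly to $|g|$, while
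$$\int g(z)\,\frac{\varphi(z+\varepsilon e)-\varphi(z)}{\varepsilon}\,dz\longrightarrow-\int\varphi\,\partial_eg\,dz.$$
This proves (4).

*Step 3: optimizing over $\Lambda$.* By (4), the distribution $\partial_e\varphi$ is locally a complex measure. Its total variation is at most $(6/c)(\Lambda\,dz+\Lambda^{-1}\mu)$, for **every** $\Lambda\in2^{\mathbb Z}$.

Write $\mu=J\,dz+\mu^\perp$ with $\mu^\perp$ singular. The singular part of $|\partial_e\varphi|$ is at most $(6/c)\Lambda^{-1}\mu^\perp$. Letting $\Lambda\to\infty$ shows that it vanishes. The density of $\partial_e\varphi$ satisfies, almost everywhere,
$$|\partial_e\varphi(z)|\le\frac6c\inf_{\Lambda\in2^{\mathbb Z}}\big(\Lambda+\Lambda^{-1}J(z)\big)\le\frac{18}{c}\sqrt{J(z)}. \tag{6}$$
For the last inequality, take $\sqrt{J(z)}\le\Lambda<2\sqrt{J(z)}$ if $J(z)>0$, and let $\Lambda\to0$ otherwise.

Since $J$ is locally integrable, $\varphi\in W^{1,2}_{\rm loc}(U)$. In particular, $\varphi$ is differentiable almost everywhere. At almost every point of differentiability,
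$$J(z)=\lim_{r\to0}\frac{|\varphi(B_r(z))|}{\pi r^2}\le|\det D\varphi(z)|.$$
Applying (6) in the two coordinate directions gives $\|D\varphi\|^2\le648\,c^{-2}|\det D\varphi|$ almost everywhere. The Jacobian does not change sign, so $\varphi$ or $\bar\varphi$ is quasiconformal. ∎

## 5. Proof of Theorem 1

Let $\eta\in\Omega_\kappa$ and $\tilde\eta\in\Omega_{\tilde\kappa}$. Let $\varphi:U\to V$ be a conjugacy, with time change $s$ defined on $O=\eta^{-1}(U)$. Proposition 9 applies with $c=\min(c(\kappa),c(\tilde\kappa))$.

*Step 1: times typical for both curves.* If $E\subset s(O)$ is null, then so is
$$s^{-1}(E)\subset\eta^{-1}\big(\varphi^{-1}(\tilde\eta(E))\big).$$
This follows from Lemma 6 and the fact that $\varphi^{-1}$ preserves null sets.

The locally monotone function $s$ is differentiable almost everywhere. The set $\{s'=0\}$ has null image under $s$, so it is itself null. Hence almost every $t\in O$ has all of the following properties:

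- $t$ is $\kappa$-typical for $\eta$, and $s(t)$ is $\tilde\kappa$-typical for $\tilde\eta$;
- $s'(t)=\omega b^2$ for some $b\in(0,\infty)$ and $\omega\in\{-1,1\}$;
- $\varphi$ is differentiable at $z=\eta(t)$, with invertible derivative.

By Lemma 6, almost every $z\in U$ is the image of such a time. Fix such a time $t$, and let $A=b^{-1}D\varphi(z)$, a real-linear map of $\mathbb C$.

*Step 2: $A$ maps $P_\kappa$ to $P_{\tilde\kappa}$.* Choose a continuous map $\Phi:\mathbb C\to\mathbb C$ that agrees with $\varphi$ near $z$. Choose a homeomorphism $\Sigma$ of $\mathbb R$ that agrees with $s$ near $t$. Define
$$\Phi_r(w)=\frac{\Phi(z+rw)-\Phi(z)}{br},\qquad\theta_r(u)=\frac{\Sigma^{-1}(s(t)+b^2r^2u)-t}{r^2}.$$
As $r\to0$, we have $\Phi_r\to A$ and $\theta_r(u)\to\omega u$, both locally uniformly. On any fixed compact interval, for all small $r$, the conjugacy relation gives
$$\tilde\eta_{s(t),br}=\Phi_r\circ\eta_{t,r}\circ\theta_r. \tag{7}$$

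Now take $r=e^{-x}$ with $x$ uniform on $[0,X]$, and let $X\to\infty$. The curves are fixed, so $x$ is the only source of randomness, and $r\to0$ in probability.

Since $t$ is typical, $(\Phi_r,\eta_{t,r},\theta_r)$ converges in law to $(A,\gamma,\omega\,\mathrm{id})$, where $\gamma\sim P_\kappa$. Composition is continuous for locally uniform convergence. So the right side of (7) converges in law to $A\gamma(\omega\,\cdot)$, which has the law of $A\gamma$ by (F1).

The left side of (7) converges in law to $P_{\tilde\kappa}$. Indeed, $s(t)$ is typical, and the factor $b$ only shifts $x$ by a constant. Thus
$$\gamma\sim P_\kappa\quad\Longrightarrow\quad A\gamma\sim P_{\tilde\kappa}. \tag{8}$$

*Step 3: conclusion.* Invertible linear maps preserve Hausdorff dimension. So (8) and (F4) give $\kappa=\tilde\kappa$.

View $\gamma(1)$ as a column vector in $\mathbb R^2$. By rotation invariance and Proposition 7, $\mathbb E[\gamma(1)\gamma(1)^{\mathsf T}]=\sigma^2\,\mathrm{Id}$ with $0<\sigma<\infty$. Then (8) gives $AA^{\mathsf T}=\mathrm{Id}$.

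Thus $D\varphi(z)$ is a positive multiple of an orthogonal matrix for almost every $z\in U$. Whichever of $\varphi$ and $\bar\varphi$ is quasiconformal therefore satisfies the Cauchy–Riemann equations almost everywhere. By Weyl's lemma, it is conformal. ∎

## 6. Proofs of the corollaries

### 6.1 Self-intersections

*Proof of Corollary 2.* The maps $\eta$ and $\tilde\eta\circ s$ are closed continuous surjections onto $\mathbb C$, hence quotient maps. They have the same fibres, so $\tilde\eta\circ s=S\circ\eta$ for a homeomorphism $S$ of $\mathbb C$. By Theorem 1, $\kappa=\tilde\kappa$ and $S$ is a similarity. If $S$ multiplies distances by $\rho$, comparing areas gives $|s(v)-s(u)|=\rho^2|v-u|$. So $s$ is affine.

For the second assertion, we normalize each surjective $\gamma\in\mathcal C$ as follows. Fix an enumeration of $\mathbb Q$. Let $q$ be the first rational with $\gamma(q)\ne\gamma(0)$. Let $q'$ be the first rational for which $\gamma(0),\gamma(q),\gamma(q')$ are not collinear. Put $N(\gamma)=S_\gamma\circ\gamma$, where $S_\gamma$ is the unique similarity sending these three points to $0$, to $1$ and into $\mathbb H$, respectively. The map $N$ is Borel, and it is unchanged when $\gamma$ is composed with a similarity.

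Give the closed subsets of $\mathbb R^2$ the standard (Effros) Borel structure. The map $\mathcal E$ is Borel, because $\{\gamma:\mathcal E(\gamma)\cap K\ne\emptyset\}$ is closed for compact $K$. Hence
$$\big\{(\mathcal E(\eta\circ s),N(\eta\circ s)):\eta\in\Omega_\kappa,\ s\in\operatorname{Homeo}(\mathbb R)\big\}$$
is an analytic set. By the first assertion, it is the graph of a function. By Lusin's separation theorem, a function with analytic graph is Borel on its domain. It then extends to a Borel map on the whole space [K, Theorems 14.7 and 12.2]. This extension is $\Psi_\kappa$. ∎

### 6.2 Contour functions

We use the following results of [HS, Theorem 1.3(i)–(ii), Section 4 and Lemma 5.2]. Put $d=1+2/\kappa$.

**(F5)** Almost surely, $L$ and $R$ are continuous with lower limit $-\infty$ at both ends of $\mathbb R$, and $\mathcal E(\eta)$ is the equivalence relation generated by $\sim_L$ and $\sim_R$. For fixed $u,v$, almost surely $L_v-L_u$ is the difference of the $d$-dimensional Minkowski contents of the left frontiers at times $v$ and $u$, with their common part removed. The same holds for $R$.

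Let $\mathbb T_L=\mathbb R/{\sim_L}$ be the real tree coded by $L$ (see [LG]), and let $q_L:\mathbb R\to\mathbb T_L$ be the continuous projection. For $u<v$, the distance between $q_L(u)$ and $q_L(v)$ is $L_u+L_v-2\min_{[u,v]}L$. A real tree contains no Jordan curve, and any two distinct points of it are joined by a unique arc.

**Lemma 10.** *Let $Y\subset\mathbb C$, and suppose that $\mathcal E(\eta)$ and $\sim_L$ agree on $\eta^{-1}(Y)$. Then $\eta(t)\mapsto q_L(t)$ is a continuous injection $Y\to\mathbb T_L$. In particular, $Y$ contains no Jordan curve, and it contains at most one arc between any two points.*

*Proof.* The map is well defined and injective by hypothesis. Suppose that $\eta(t_n)\to\eta(t)$ within $Y$. The sequence $(t_n)$ is bounded, because $\eta$ is proper. Every subsequential limit $t'$ satisfies $\eta(t')=\eta(t)$, and so $q_L(t')=q_L(t)$. Hence $q_L(t_n)\to q_L(t)$. ∎

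*Proof of Corollary 3.* Part (a) follows from (F5) and Corollary 2.

In (b) the hypothesis of (a) holds. So $\tilde\eta\circ s=S\circ\eta$ and $s(t)=\rho^2t+s(0)$, where $S$ is a similarity of ratio $\rho$.

By Fubini's theorem, almost surely the Minkowski content formula in (F5) holds at almost every pair of times, for each of the two curves. Since $s$ is affine, for almost every $(u,v)$ it holds both for $\eta$ at $(u,v)$ and for $\tilde\eta$ at $(s(u),s(v))$. The map $S$ multiplies contents by $\rho^d$, and it exchanges left and right exactly when it reverses orientation. Using continuity, $\tilde Z\circ s=Z$ and $Z_0=0$, we obtain
$$(L,R)=\begin{cases}\rho^d(L,R)&\text{if $S$ preserves orientation,}\\ \rho^d(R,L)&\text{otherwise.}\end{cases}$$
In the second case, $\sim_L$ and $\sim_R$ coincide, so both equal $\mathcal E(\eta)$. This contradicts Lemma 10 with $Y=\mathbb C$. So the first case holds, and $\rho=1$ because $L$ is not identically zero. If also $s(0)=0$, then $s=\mathrm{id}$ and $S(0)=0$. ∎

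### 6.3 One tree

We need one more known fact.

**(F6)** For $\kappa\ge8$, almost surely $\mathcal T_L\cap\mathcal T_R=\emptyset$.

This says that in this range west-going and east-going flow lines do not meet, except at a common starting point. See [MS], [DMS, §8.2] and [CL, §8].

The passage from a tree to its Peano curve is studied in general in [CG]. We give a direct argument for the case we need.

*Proof of Corollary 4.* We show that the order of the simple times, up to reversal, can be read from the pair $(\mathbb C,\mathcal T_L)$ in purely topological terms.

By (F5), Lemma 10 applies to $Y=\mathbb C\setminus\mathcal T_R$. By (F6), this set contains $\mathcal T_L$. The same statements hold with $L$ and $R$ exchanged.

For $u<v$, the arc from $q_L(u)$ to $q_L(v)$ in $\mathbb T_L$ is
$$\big\{q_L(w):w\in[u,v],\ L_w=\min\nolimits_{[u,w]}L\ \text{ or }\ L_w=\min\nolimits_{[w,v]}L\big\}. \tag{9}$$
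Since $L$ is unbounded below in both directions, each interior point of this arc has at least two preimages under $q_L$. The map $q_L(w)\mapsto\eta(w)$ is continuous on the compact quotient $q_L([u,v])$. It sends the interior of the arc injectively into $\mathcal T_L$. Call the resulting path $\alpha_L(u,v)$, and define $\alpha_R(u,v)$ in the same way.

*Recovering $\mathcal T_R$.* We claim that a point $z\notin\mathcal T_L$ lies in $\mathcal T_R$ if and only if $\mathcal T_L\cup\{z\}$ contains a Jordan curve. If $z\notin\mathcal T_R$, there is no such curve, by Lemma 10. If $z\in\mathcal T_R$, write $z=\eta(u)=\eta(v)$ with $u<v$. Since $z\notin\mathcal T_L$, we have $q_L(u)\ne q_L(v)$, and $\alpha_L(u,v)$ is such a curve.

It follows that $\varphi(\mathcal T_R)=\tilde{\mathcal T}_R$. The points outside $\mathcal T_L\cup\mathcal T_R$ are exactly those visited once. So $s_0=\tilde\eta^{-1}\circ\varphi\circ\eta$ is a bijection between the simple times of the two curves.

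*Recovering the order.* Let $u<v$ be simple times. By Lemma 10, $\alpha_L(u,v)$ is the unique arc from $\eta(u)$ to $\eta(v)$ that avoids $\mathcal T_R$. Likewise, $\alpha_R(u,v)$ is the unique such arc that avoids $\mathcal T_L$. By (F6), their union is a Jordan curve $\Gamma$. By uniqueness, $\varphi(\Gamma)$ is the corresponding curve for $\tilde\eta$ and the times $s_0(u),s_0(v)$.

The closed sets $\eta([u,v])$ and $\eta(\mathbb R\setminus(u,v))$ cover $\mathbb C$. We claim that they meet only in $\Gamma$. Suppose that $\eta(w)=\eta(w')$ with $w\in[u,v]$ and $w'\notin(u,v)$. By (F5) and (F6), either $w\sim_Lw'$ or $w\sim_Rw'$. Then (9), or its analogue for $R$, shows that $\eta(w)\in\Gamma$.

After removing $\Gamma$, the two sets therefore partition $\mathbb C\setminus\Gamma$ into relatively closed sets. Both are nonempty, since each contains the image of a simple time other than $u$ and $v$. So they are the two components of $\mathbb C\setminus\Gamma$, and the first is the bounded one. Thus a simple time $w$ lies in $(u,v)$ if and only if $\eta(w)$ lies inside $\Gamma$.

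Hence $s_0$ preserves betweenness, so it is monotone. By Lemma 6 its domain and range are dense, so it extends to a homeomorphism $s$ of $\mathbb R$. By continuity, $\varphi\circ\eta=\tilde\eta\circ s$. Now apply Theorem 1 with $U=V=\mathbb C$. ∎

### 6.4 Chordal SLE

*Proof of Corollary 5.* For $\kappa\ge8$, the set $D=\mathbb C\setminus\eta((-\infty,0])$ is a simply connected domain. Conditionally on $D$, the curve $\eta|_{[0,\infty)}$ is a chordal SLE$_\kappa$ in $D$ from $0$ to $\infty$, up to parametrization [DMS, §1.4.1].

After enlarging the probability space, we may therefore assume that $\gamma$ is a reparametrization of $f\circ\eta|_{[0,\infty)}$, where $\eta\sim P_\kappa$ and $f:D\to\mathbb H$ is conformal. Represent $\tilde\gamma$ in the same way by $\tilde\eta$ and $\tilde f:\tilde D\to\mathbb H$.

We have $\varphi(\mathbb H)=\mathbb H$, and both $\eta^{-1}(D)$ and $\tilde\eta^{-1}(\tilde D)$ are contained in $(0,\infty)$. So $\tilde f^{-1}\circ\varphi\circ f:D\to\tilde D$ is a conjugacy from $\eta$ to $\tilde\eta$. By Theorem 1, $\kappa=\tilde\kappa$ and $\varphi$ is a conformal or anticonformal automorphism of $\mathbb H$. It fixes $0$ and $\infty$, so it has the stated form. ∎
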